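\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\F}{{\bf F}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\E}{{\bf E}}
\newcommand{\m}{{\sf m}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\Box$\vspace{3mm}}

\begin{document}

\title{On the number of newforms with a given residual representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let
$$\rhobar:G_\Q\rightarrow GL_2(\F_p)$$
be an irreducible, semistable, modular representation of weight $2$ and
conductor $N$. The squarefree levels prime to $p$ at which $\rhobar$ arises
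from a newform were determined in [Ri] and [DT]. They are the numbers $NQ$
such that $\tr\rhobar({\rm Frob}_q)=\pm(q+1)$ for every prime $q|Q$. It is
natural to ask next for the number $n(Q)$ of newforms of level $NQ$ that
give rise to $\rhobar$. This is the rank of a new quotient of a Hecke ring.
By [W] and [TW] it is also the rank of a deformation ring, but those
theorems do not compute it. Two facts are known.
\begin{enumerate}
\item For specially constructed $Q$ one has $n(Q)=1$. This consequence of
Ramakrishna's method [R] is the starting point of Khare's proof [K] of the
isomorphism between deformation rings and Hecke rings. Levels with other
prescribed deformation rings are constructed in [KR1].
\item One always has $n(Q)\geq e(Q)$, where $e(Q)$ is a product of
multiplicities of local deformation rings. This kind of inequality goes back
to Kisin [Ki], and the multiplicities were computed by Shotton [Sh] (see
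also [Man]).
\end{enumerate}
For general $Q$ we know of no published upper bound essentially better than
the dimension of the space of newforms, which is about $NQ$. The question
for the Eisenstein ideal was raised by Mazur [Ma] and is studied in [WW].

In this article we prove, for surjective $\rhobar$ and $p\geq7$, that
$e(Q)$ is the true order of magnitude of $n(Q)$ (Theorem \ref{main}). We
allow all level raising primes, including the primes $q\equiv\pm1$ mod $p$
that are excluded in [K]; these turn out to govern the growth of $n(Q)$. As
a consequence $\log n(Q)$ obeys an Erd\H{o}s--Kac law with explicit mean and
variance (Corollary \ref{clt}). Levels are counted as in Gerth's work [Ge]:
we take all $Q\leq X$ with $t$ prime factors, let $X\rightarrow\infty$, and
then let $t\rightarrow\infty$. We do not obtain a bound at every individual
level, and prime levels remain out of reach.

The proof has two steps.
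\begin{enumerate}
\item We present the deformation ring by power series in the ramification at
the primes of $Q$. Their multilinear coefficients are analogues of Milnor's
linking numbers (cf.\ [Mo]), and we show that these are equidistributed
(Proposition \ref{equi}). The passage to alternating sums over a cube of
primes is an idea of Smith [Sm], and the use of Poitou--Tate duality with a
pair of primes comes from [KLR].
\item We have no control over the remaining coefficients. Moreover the rings
are singular and of unbounded embedding dimension. We deal with both
difficulties by showing that the increments of certain Samuel multiplicities
shrink in expectation from one degree to the next, whatever the uncontrolled
coefficients are (Proposition \ref{mult}). The argument is modelled on the
intersection algorithm of St\"uckrad and Vogel [SV].
\end{enumerate}

\section{Deformation rings and Hecke rings}

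Let $p\geq7$. We assume that $\rhobar:G_\Q\rightarrow GL_2(\F_p)$ has the
following properties.
\begin{itemize}
\item It is modular and surjective, with cyclotomic determinant.
\item It is finite at $p$.
\item Inertia acts unipotently at every prime other than $p$.
\end{itemize}
An example is $E[p]$, for a semistable elliptic curve $E$ and a prime
$p\geq11$ of good reduction. Let $N$ be the conductor of $\rhobar$, let $S$
be the set of primes dividing $Np$, and let $K$ be the field cut out by
$\rhobar$. Write $\Ad=\Ad^0(\rhobar)$. The modules $\Ad$ and $\Ad(1)$ are
absolutely irreducible and non-isomorphic, and $H^1(GL_2(\F_p),-)$ vanishes
on both. All lifts of $\rhobar$ will have cyclotomic determinant.

\begin{definition}
A prime $q\notin S$ is {\bf admissible} if
$\tr\rhobar({\rm Frob}_q)=\epsilon(q+1)$ for a sign $\epsilon=\pm1$. An
admissible prime is {\bf special} if $q\not\equiv\pm1$ mod $p$, and
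{\bf scalar} if $\rhobar({\rm Frob}_q)=\pm1$.
\end{definition}

The sign is unique unless $q\equiv-1$ mod $p$, when both signs occur. The
letter $Q$ denotes a finite set of admissible primes, and also their
product. Let $a(Q)$ be the number of $q\in Q$ with $q\equiv-1$ mod $p$, and
let $s(Q)$ be the number of scalar $q\in Q$. We put
$$e(Q)=2^{a(Q)}4^{s(Q)}.$$

\subsection{Deformation rings}

Let $q$ be admissible with sign $\epsilon$. Let $\sigma_q$ be a Frobenius
element and $\tau_q$ a generator of the $\Z_p$-quotient of inertia. A lift
$\rho$ of $\rhobar|_{G_q}$ is given by $\Phi=\rho(\sigma_q)$ and
$T=\rho(\tau_q)-1$. The Steinberg lifting ring $R_q^\epsilon$ is defined by
$$\tr\Phi=\epsilon(q+1),\qquad \tr T=0,\qquad
T^2=(\Phi-\epsilon q)T=T(\Phi-\epsilon)=0.$$
It is Cohen--Macaulay and flat over $\Z_p$ of relative dimension $3$ ([Sh],
Section 5). We describe it modulo $p$.

Suppose first that $q$ is not scalar. For any lift $\Phi$ of
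$\rhobar(\sigma_q)$ we define a matrix $\nu(\Phi)$ of trace zero. If
$q\equiv1$ mod $p$, put $\nu(\Phi)=\Phi-\frac12\tr\Phi$. Otherwise
$\rhobar(\sigma_q)$ has distinct eigenvalues $\epsilon$ and $\epsilon q$.
Let $\pi_\epsilon,\pi_{\epsilon q}$ be the corresponding projectors of
$\Phi$, and put $\nu(\Phi)=\pi_{\epsilon q}\nu_0\pi_\epsilon$, where $\nu_0$
is a fixed matrix for which this is residually non-zero. Put
$$V_q=\F_p,\qquad Y(\Phi)=\tr\Phi-\epsilon(q+1).$$
Then $R_q^\epsilon/p$ classifies pairs $(\Phi,x)$ with $Y(\Phi)=0$, by
$T=x\nu(\Phi)$. It is smooth.

Suppose next that $q$ is scalar, and put $A=\Phi-\epsilon$. Then
$R_q^\epsilon/p$ is the completion at the origin of the cone
$${\cal C}=\{(A,T)\in\slt\times\slt:\ A^2=AT=TA=T^2=0\}.$$
This is the cone over ${\bf P}^1\times{\bf P}^1$ embedded by
${\cal O}(2,1)$, and it has multiplicity $4$. In this case we put
$$V_q=\slt,\qquad Y(\Phi)=\Phi-\textstyle\frac12\tr\Phi,\qquad \nu(\Phi)=1.$$

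In all cases $Y$ has values in $V_q$. The following hold over $\F_p$-algebras,
for $x$ with values in $V_q$.
\begin{itemize}
\item[(L1)] If $Y(\Phi)=0$, then $\Phi\,x\nu(\Phi)\,\Phi^{-1}=q\,x\nu(\Phi)$.
\item[(L2)] If $g$ lifts the identity, then
$g\,x\nu(\Phi)\,g^{-1}=x'\nu(g\Phi g^{-1})$. Here $x'$ is the image of $x$
under a linear map congruent to $1$ modulo the entries of $g-1$.
\end{itemize}

Given $Q$ and signs $\epsilon=(\epsilon_q)_{q\in Q}$, let $R_Q^\epsilon$ be
the universal ring for deformations that are unramified outside $S\cup Q$,
finite at $p$, unipotently ramified at the primes dividing $N$, and of type
$R_q^{\epsilon_q}$ at each $q\in Q$. The local conditions at $S$ are smooth.
When $Q$ consists of special primes this is the ring $R_Q^{Q-{\rm new}}$ of
[K]. Its Selmer group and dual Selmer group then have the same dimension,
and we call $Q$ {\it auxiliary} if they vanish.

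\subsection{Hecke rings}

Let $n(Q)$ be the number of newforms in $S_2(\Gamma_0(NQ),\overline{\Q}_p)$
with residual representation $\rhobar$. This is the $\Z_p$-rank of the new
quotient of the Hecke ring of level $NQ$ localised at $\rhobar$. Let
$n(Q,\epsilon)$ count those newforms with $a_q=\epsilon_q$ for all $q\in Q$.
Thus $n(Q)=\sum_\epsilon n(Q,\epsilon)$, a sum of $2^{a(Q)}$ terms. The
following is well known.

\begin{prop}\label{lower}
We have $n(Q,\epsilon)=\dim_{\F_p}R_Q^\epsilon/p\geq4^{s(Q)}$. In particular
$n(Q)\geq e(Q)$.
\end{prop}

\pf The deformation ring with no condition at $Q$ is a reduced Hecke ring,
finite and flat over $\Z_p$ ([W], [TW]; see [DDT], Theorem 3.42). Its
quotient $R_Q^\epsilon$ is therefore finite over $\Z_p$, and
$R_Q^\epsilon[1/p]$ is a product of fields whose points are modular. These
points are ramified at each $q\in Q$, because $q+1>2\sqrt q$. So they
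correspond to the newforms counted by $n(Q,\epsilon)$.

Present the framed version of $R_Q^\epsilon$ as a quotient of a power series
ring over the completed tensor product of the local lifting rings. This
power series ring is Cohen--Macaulay. By the count of relations in [KW],
Proposition 4.5, and finiteness, the relations together with the framing
variables and $p$ form a system of parameters. Hence they form a regular
sequence, and $R_Q^\epsilon$ is flat. The colength of a parameter ideal is
at least the multiplicity of the ring, which modulo $p$ is $4^{s(Q)}$. \done

\subsection{The size of the Hecke rings}

Let ${\cal Q}_t(X)$ be the set of $Q\leq X$ that are products of $t$ distinct
admissible primes. Put
$$\kappa=\prod_{j\geq1}(1-p^{-j})^{-2}.$$
As $p\geq7$ we have $1<\kappa<3/2$.

\begin{theorem}\label{main}
There is $c=c(\rhobar)>0$ with the following property. For all large $t$ and
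all $X\geq X_0(t)$ there is a subset ${\cal G}\subset{\cal Q}_t(X)$ such that
$$|{\cal G}|\geq(1-2^{-ct})\,|{\cal Q}_t(X)|\qquad\mbox{and}\qquad
\frac1{|{\cal G}|}\sum_{Q\in{\cal G}}\frac{n(Q)}{e(Q)}
\leq\frac1{2-\kappa}+2^{-ct}.$$
\end{theorem}

Every term of the sum is at least $1$. The constant $1/(2-\kappa)$ is less
than $2$, and is $1+2/p+O(p^{-2})$. In particular, for every $C\geq1$,
\begin{equation}\label{tight}
e(Q)\leq n(Q)\leq C\,e(Q)
\end{equation}
for all but a proportion $2/C+2^{-ct}$ of the $Q\in{\cal Q}_t(X)$.

\begin{cor}\label{clt}
Put
$$\alpha=\frac{p+1}{2p^2-p-5},\qquad\beta=\frac2{p(2p^2-p-5)},$$
and let $\mu=\alpha+2\beta$ and $\sigma^2=\alpha+4\beta-\mu^2$. For every
real $z$,
$$\lim_{t\rightarrow\infty}\limsup_{X\rightarrow\infty}
\left|\frac{|\{Q\in{\cal Q}_t(X):\log_2n(Q)\leq\mu t+z\sigma\sqrt t\}|}
{|{\cal Q}_t(X)|}-\int_{-\infty}^z\frac{e^{-u^2/2}}{\sqrt{2\pi}}\,du\right|=0.$$
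\end{cor}

\pf There are $p(2p^2-p-5)$ elements of $GL_2(\F_p)$ with
${\rm tr}=\pm(1+\det)$. Of these, $p(p+1)$ have determinant $-1$ and two are
scalar. For fixed $t$ the Frobenius classes of the prime factors of $Q$
become independent as $X\rightarrow\infty$. So $\log_2e(Q)$ tends in law to a
sum of $t$ independent variables, each equal to $1$ with probability
$\alpha$, to $2$ with probability $\beta$, and to $0$ otherwise. Now apply
the central limit theorem and (\ref{tight}). \done

\section{Proof of Theorem \ref{main}}

Throughout, $t$ is large and fixed, and $o(1)$ refers to
$X\rightarrow\infty$. ``Exponentially small'' means $O(2^{-c't})$ for some
$c'>0$ depending only on $\rhobar$. We write $\E$ for expectation.

\subsection{Some preliminaries}

\noindent{\bf Boxes.} Write $Q=q_1\cdots q_t$ with $q_1<\cdots<q_t$. By the
prime number theorem for admissible primes, the numbers
$\log\log q_j/\log\log X$ with $j<t$ are distributed in the limit as $t-1$
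independent uniform points of $[0,1]$ put in order. After discarding a
proportion $o(1)$ of ${\cal Q}_t(X)$, we can therefore partition it into
boxes $P_1\times\cdots\times P_t$ of the following kind. The set $P_j$
consists of all primes in $(X_j,(1+\eta)X_j]$ whose Frobenius is conjugate
under $\rhobar$ to a given matrix $\varphi_j$. Here $\eta\rightarrow0$ as
slowly as we like, while $X_1\rightarrow\infty$ and
$\log X_{j+1}/\log X_j\rightarrow\infty$, uniformly in the box.

We call a position $j$ special or scalar if its primes are, and write $V_j$
for $V_q$. We call $j$ {\it lower} if $j\leq t/100$, and {\it upper}
otherwise. We have $\alpha<0.094$ and $\beta<0.0034$, and special primes make
up more than $0.74$ of the admissible ones. By Chernoff's bound we may
discard an exponentially small proportion of the $Q$ and assume:
\begin{itemize}
\item $a=a(Q)\leq t/10$ and $s=s(Q)\leq t/250$;
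\item at least $2t/3$ upper positions and $t/200$ lower positions are special.
\end{itemize}
We fix such a box, and choose the $q_j\in P_j$ independently and uniformly.

\vspace{3mm}

\noindent{\bf Frobenius elements.} For a finite set $\Sigma\supset S$, let
$L_\Sigma$ be obtained from $K$ by passing $t+1$ times to the maximal
elementary abelian $p$-extension unramified outside $\Sigma$. Its degree is
bounded in terms of $t$ and $|\Sigma|$.

\begin{lemma}\label{cheb}
The decomposition groups can be chosen so that $\rhobar(\sigma_q)=\varphi_j$
for $q\in P_j$, and so that the following holds. Let $\Sigma$ consist of $S$
and at most $3t$ primes of $P_1\cup\cdots\cup P_{j-1}$. Then the $\sigma_q$,
$q\in P_j$, are equidistributed among the elements of
${\rm Gal}(L_\Sigma/\Q)$ above $\varphi_j$, with an error $o(1)$ uniform in
$\Sigma$.
\end{lemma}

\pf The discriminant $d$ of $L_\Sigma$ is $X_j^{o(1)}$. By [TZ], for fields
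of bounded degree the Chebotarev asymptotic up to $x$ holds uniformly as
$\log x/\log|d|\rightarrow\infty$, apart from the term due to an exceptional
zero. By [St], a real zero within $1/(4\log|d|)$ of $1$ comes from a
quadratic subfield. All quadratic subfields lie in the fixed field $K$, so
this term is negligible. Thus the Frobenius classes are equidistributed.

Now choose each $\sigma_q$ independently and uniformly among its conjugates
above $\varphi_j$. There are $X_j^{o(1)}$ sets $\Sigma$ and
$X_j^{1-o(1)}$ primes $q$. By Chebyshev's inequality almost all choices
work. \done

We fix a primitive $p$-th root of unity and take each $\tau_q$ to multiply
$q^{1/p}$ by it. Let $M$ be an $\F_p[G_\Q]$-module unramified at $q$, with
Cartier dual $M^*$. The local pairing of $k\in H^1(G_q,M)$ with an unramified
$h\in H^1(G_q,M^*)$ is then
\begin{equation}\label{pair}
\langle k,h\rangle_q=\langle k(\tau_q),h(\sigma_q)\rangle,
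\end{equation}
with a suitable sign convention that is independent of $q$.

\vspace{3mm}

\noindent{\bf An auxiliary subset.} Let $r$ be the dimension of the Selmer
group for $Q=\emptyset$. Recall the basic step of Ramakrishna's method ([R];
[KR], Lemma 8). Suppose a set of special primes has a non-zero Selmer class
and a non-zero dual Selmer class. Adjoining a special prime at which both
classes are locally non-zero lowers both dimensions by one. The two classes
cut out disjoint extensions of $K$ with groups $\Ad$ and $\Ad(1)$. So by
Lemma \ref{cheb}, a prime in a later special position has this property with
probability $(1-1/p)^2+o(1)>1/2$.

If $r=0$ put $Q_0=\emptyset$. Otherwise divide the special lower positions
into blocks of $r$. Each block is auxiliary with probability at least
$2^{-r}$, independently of the others. Except with exponentially small
probability some block is auxiliary; let $Q_0$ be the first.

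We fix the positions and the primes of $Q_0$, and remove these positions
from consideration. That the earlier blocks are not auxiliary is an event
$\cal E$ depending only on the remaining lower primes. We also fix a sign for
each position. Put $S_0=S\cup Q_0$, and let $\cal P$ be the union of the
remaining sets $P_j$.

\vspace{3mm}

\noindent{\bf Equations.} Consider the deformations to $\F_p$-algebras that
satisfy our conditions at $S_0$ and are unramified outside
$S_0\cup{\cal P}$, with no condition at $\cal P$. Choose a lift representing
the universal such deformation, and call its specialisations
{\it normalised}. Each of these deformations has a unique normalised
representative.

Since $Q_0$ is auxiliary, the universal ring is topologically generated by
the entries of the matrices $T_q=\rho(\tau_q)-1$, $q\in{\cal P}$. So there
are matrices $F_q(T)$ of power series in these entries, of determinant $q$,
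such that $\rho(\sigma_q)=F_q(T)$ for every normalised $\rho$. Let $x_q$ be
a variable with values in $V_q$. By successive approximation the system
$$T_q=x_q\,\nu(F_q(T))\qquad(q\in{\cal P})$$
has a unique solution $T(x)$, both in power series and after specialising
the $x_q$ into the maximal ideal of a complete local ring. Put
$$y_q(x)=Y(F_q(T(x))).$$
We say that a normalised $\rho$ {\it has parameter} $x$ if
$\rho(\tau_q)=1+x_q\nu(\rho(\sigma_q))$ for all $q\in{\cal P}$. In that case
\begin{equation}\label{param}
Y(\rho(\sigma_q))=y_q(x)\qquad\mbox{for all }q\in{\cal P}.
\end{equation}

For a tuple $(q_j)$, set $x_q=0$ for $q$ outside the tuple, and write
$x_j,y_j$ for $x_{q_j},y_{q_j}$. Let $\cal X$ be the product of an affine
line with coordinate $x_j$ for each non-scalar position, and a copy of
$\cal C$ with coordinates $(A_j,x_j)$ for each scalar position. Let
$({\cal O},\m)$ be its completed local ring at the origin. This ring is
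Cohen--Macaulay, of dimension $n=t-r+2s$ and multiplicity $4^s$.

Let $f_1,\ldots,f_n\in\m$ be the $y_j$ for non-scalar $j$, together with the
three coordinates of $y_j-A_j$ for scalar $j$. By (\ref{param}),
$R_Q^\epsilon/p$ is a quotient of ${\cal O}/(f_1,\ldots,f_n)$. Hence
\begin{equation}\label{upper}
n(Q,\epsilon)\leq{\rm length}\ {\cal O}/(f_1,\ldots,f_n).
\end{equation}

\subsection{Equidistribution of the multilinear coefficients}

The series $y_q$ were chosen once for all of $\cal P$. So the coefficient of
a monomial in $y_i$ depends only on $q_i$ and on those $q_j$ whose variables
occur in the monomial. For a set $U$ of at least two positions and $i\in U$,
let
$$c_i(U)\in V_i\otimes\bigotimes_{j\in U\setminus\{i\}}V_j^\vee$$
be the part of $y_i$ that is linear in each $x_j$, $j\in U\setminus\{i\}$,
and involves no other variable. Here $V^\vee$ is the linear dual of $V$.

\begin{prop}\label{equi}
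Let $1\leq D<t$. Consider the $c_i(U)$ for which $|U|=D+1$ and $U$ contains
an upper position. Up to an error $o(1)$, they are jointly uniformly
distributed, and are independent of the collection consisting of $\cal E$
and all the other coefficients of degree at most $D$ of the $y_j$.
\end{prop}

\pf {\it Step 1: passage to a cube.} Let $\psi$ be a non-trivial character
of $\F_p$. Fix $U$ as in the statement, and a non-zero linear form $\lambda$
in $(c_i(U))_{i\in U}$. Every other coefficient of degree at most $D$ is
independent of $q_j$ for some $j\in U$, and so is the indicator of $\cal E$.
By Fourier inversion it is enough to prove
$$\E\Big(\psi(\lambda)\prod_{j\in U}g_j\Big)=o(1)$$
whenever $|g_j|\leq1$ and $g_j$ does not depend on $q_j$.

Take two independent primes $q_j,q_j'\in P_j$ for each $j\in U$. For
$J\subset U$ let $\partial_J$ denote the alternating sum over the choices of
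$q_j$ or $q_j'$ for $j\in J$. Applying the Cauchy--Schwarz inequality once in
each variable, as for the box norms of [Go], we are reduced to proving
$\E\,\psi(\partial_U\lambda)=o(1)$.

Let $b$ be the largest element of $U$, an upper position, and put
$U'=U\setminus\{b\}$. Consider the following conditions. In each of them the
primes at positions outside $J$ range over both choices.
\begin{itemize}
\item[(C1)] $\partial_Jc_i(W)=0$ whenever $W\subset U'$, $|W|\geq2$, $i\in W$
and $\emptyset\neq J\subset W$.
\item[(C2)] $\partial_Jc_b(J\cup\{b\})=0$ whenever
$\emptyset\neq J\subsetneq U'$.
\end{itemize}
We claim that
$\E\,\psi(\partial_U\lambda)\ll_t
\E\big(1_{\rm C1}1_{\rm C2}\,\psi(\partial_U\lambda)\big)$.

To see this, fix $j\in U'$ and all primes other than $q_j,q_j'$. The
conditions with $j\in J$ say that a certain function $H$, with a bounded
number of values, has $H(q_j)=H(q_j')$. The product of
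$\psi(\partial_U\lambda)$ with the indicator of the other conditions has the
form $g(q_j)\overline{g(q_j')}$. So the mean over $q_j,q_j'$ is
$$\sum_z|\E(g\,1_{H=z})|^2\gg_t|\E\,g|^2.$$
This removes the conditions with $j\in J$. Doing it for each $j\in U'$ in
turn proves the claim.

We now fix distinct primes $q_j,q_j'$ $(j\in U')$ satisfying (C1); the cases
$q_j=q_j'$ contribute $o(1)$. For $q\in P_b$ put
$$\Delta_i(q)=\partial_{U'}c_i(U)\qquad(i\in U),$$
evaluated with $q$ in position $b$. It remains to prove
\begin{equation}\label{goal}
\E_{q\in P_b}\Big(1_{\rm C2}(q)\,\psi\big(\lambda(\Delta(q))\big)\Big)=o(1).
\end{equation}
Let $\Sigma=S_0\cup\{q_j,q_j':j\in U'\}$, and let $G_\Sigma$ be the Galois
group of the maximal extension of $\Q$ unramified outside $\Sigma$ and
$\infty$.

\vspace{2mm}

{\it Step 2: a representation attached to the cube.} Put
$$B=\bigotimes_{j\in U'}(\F_p\oplus V_j^\vee),$$
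where each $V_j^\vee$ has square zero. Let
$\mathfrak t=\bigotimes_jV_j^\vee$ be the socle of $B$, and let
$B_l=B/(V_l^\vee)$ for $l\in U'$. Let $\iota_j\in V_j^\vee\otimes V_j$ be the
identity tensor. Define a $B$-valued parameter $\xi$ by $\xi_{q_j}=\iota_j$,
$\xi_{q_j'}=-\iota_j$, and $\xi_q=0$ otherwise.

Evaluation at $\xi$ kills all monomials that involve some position twice,
and forms alternating sums of the other coefficients. So (C1) implies that
$y_{q_j}(\xi)$ and $y_{q_j'}(\xi)$ vanish in $B_j$. Likewise (C2) says that
$y_q(\xi)$ has entries in $\mathfrak t$, and then $y_q(\xi)=\Delta_b(q)$.

There is a normalised $\rho_B:G_\Sigma\rightarrow GL_2(B)$ with parameter
$\xi$. Indeed, for $v=q_j$ or $q_j'$, the matrix $T_v(\xi)$ has entries in
$V_j^\vee B$. By (L1), the matrices $F_v(T(\xi))$ and $1+T_v(\xi)$ therefore
satisfy the tame relation, and define a local lift. We construct $\rho_B$ by
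induction along small extensions. At each stage local lifts exist at all
primes of $\Sigma$. The dual Selmer group of $Q_0$ vanishes, so by
Poitou--Tate duality a global lift exists. For the same reason it can be
changed by a cocycle so as to satisfy the conditions at $S_0$ and to take the
prescribed values on the $\tau_v$. Normalising it does not alter these values.

The coordinates of $\rho_B$ modulo $\m_B^2$ are classes in
$H^1(G_\Sigma,\Ad)$ with linearly independent ramification. As $\Ad$ is
absolutely irreducible and $[\slt,\slt]=\slt$, it follows that $\rho_B(G_K)$
is the whole kernel of $SL_2(B)\rightarrow SL_2(\F_p)$. Consequently
\begin{equation}\label{onto}
\F_p[G_\Sigma]\rightarrow{\rm End}_B(\Ad^0(\rho_B)(1))
\quad\mbox{is surjective.}
\end{equation}
Indeed, it is surjective modulo $\m_B$ by Burnside's theorem. Modulo
$\m_B^2$ its image contains $\m_B/\m_B^2\otimes{\rm ad}(\slt)$, and hence is
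everything. This implies (\ref{onto}).

\vspace{2mm}

{\it Step 3: comparison of two primes.} For $l\in U'$ let $\rho_l$ be the
reduction of $\rho_B$ to $B_l$, and put $M_l=\Ad^0(\rho_l)$. Let $\Gamma$ be
the kernel of $\rho_B$ mod $\mathfrak t$. It acts trivially on all $M_l$ and
$M_l^*$. The representation $\rho_B$ and all cocycles of $G_\Sigma$ with
values in $M_l^*$ factor through ${\rm Gal}(L_\Sigma/\Q)$.

Suppose that $q\in P_b$ satisfies (C2). Suppose that $\tilde q\in P_b$ is
another prime, with $\sigma_{\tilde q}=\gamma\sigma_q$ in
${\rm Gal}(L_\Sigma/\Q)$ for some $\gamma\in\Gamma$. By (\ref{param}),
$\tilde q$ also satisfies (C2), and
\begin{equation}\label{direct}
\Delta_b(\tilde q)-\Delta_b(q)
=Y(\rho_B(\gamma\sigma_q))-Y(\rho_B(\sigma_q)).
\end{equation}

To compare the other $\Delta_l$, fix $l\in U'$ and $x\in V_b$, and put
$Z=x\nu(\rho_l(\sigma_q))\in M_l$. Let $\theta$ be a non-zero element of the
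socle of $B_l$, so that $\Ad\simeq\theta M_l\subset M_l$. Let
$w\in H^1(G_{q_l},\Ad)$ be unramified. Write $dY(w)\in V_l$ for the first
order variation of $Y$ that it defines; every element of $V_l$ arises in this
way. Assume that
\begin{equation}\label{ortho}
\langle Z,h(\gamma)\rangle+\langle\theta w,h\rangle_{q_l}=0
\qquad\mbox{for all }h\in H^1(G_\Sigma,M_l^*).
\end{equation}
We claim that then
\begin{equation}\label{shift}
\big(\Delta_l(\tilde q)-\Delta_l(q)\big)(x)=\theta\,dY(w).
\end{equation}

By (L1) and (C2) there are local cocycles at $\tilde q$ and $q$ taking
$\tau_{\tilde q}$ to $Z$ and $\tau_q$ to $-Z$. Also
$h(\sigma_{\tilde q})-h(\sigma_q)=h(\gamma)$. So by (\ref{pair}),
(\ref{ortho}) and Poitou--Tate duality there is a class
$k\in H^1(G_{\Sigma\cup\{q,\tilde q\}},M_l)$ with these values on inertia,
which equals $\theta w$ at $q_l$ and is trivial at the other primes of
$\Sigma$.

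Let $\rho'$ be the normalisation of $(1+\delta k)\rho_l$, over
$B_l[\delta]/(\delta^2)$. By (L2) it has a parameter $\xi'$, of the following
form. We have $\xi'_{\tilde q}=\delta x$ and $\xi'_q=-\delta x$. At $q_l$ and
$q_l'$ the parameter is zero. For $j\neq l$, the parameters at $q_j$ and
$q_j'$ differ from those of $\xi$ by vectors with entries in
$\delta V_j^\vee B_l$.

We compute the coefficient of $\delta$ in $(y_{q_l}-y_{q_l'})(\xi')$ in two
ways. By (\ref{param}) it is $\theta\,dY(w)$, since $Y$ vanishes on
$\rho_l(\sigma_{q_l})$ and $\rho_l(\sigma_{q_l'})$. On the other hand we can
use Taylor's formula. The change of parameter at $q_j$ or $q_j'$ contributes
a combination of the sums $\partial_{W\setminus\{j\}}c_l(W)$ with
$\{j,l\}\subset W\subset U'$. These vanish by (C1). The changes at $\tilde q$
and $q$ contribute an element whose component in the socle of $B_l$ is the
left side of (\ref{shift}). This proves the claim.

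In particular, taking $w=0$, we see that $\Delta_l(\tilde q)=\Delta_l(q)$ if
$h(\gamma)=0$ for all $h\in H^1(G_\Sigma,M_l^*)$. The case $\gamma=1$ shows
that the function in (\ref{goal}) depends only on the image of $\sigma_q$ in
${\rm Gal}(L_\Sigma/\Q)$.

\vspace{2mm}

{\it Step 4: moving one coefficient at a time.} We show that for every
$i\in U$ and every decomposable tensor, some $\gamma\in\Gamma$ adds that
tensor to $\Delta_i$ and fixes the other $\Delta_l$.

First let $i=b$. The group $\Gamma$ maps onto $\mathfrak t\otimes\Ad$ by
$\rho_B$. By the cocycles $h$ it maps to a module all of whose constituents
are $\Ad(1)$. Both maps are $G_\Sigma$-equivariant homomorphisms, so the
image of the pair is the product of the images. Thus we can prescribe
$\rho_B(\gamma)$ while making all $h(\gamma)$ zero. We conclude by
(\ref{direct}).

Now let $i\in U'$. Write the tensor as $\theta\otimes\phi\otimes dY(w)$,
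where $\theta$ is a product of one element of each $V_j^\vee$,
$j\in U'\setminus\{i\}$, and $\phi\in V_b^\vee$. Evaluation gives a
surjection
$$\ker\rho_B\rightarrow{\rm Hom}\big(H^1(G_\Sigma,\Ad(1)),\Ad(1)\big).$$
This is because $\Ad(1)$ is absolutely irreducible, has no $H^1$ on
$GL_2(\F_p)$, and is not a constituent of $\rho_B(G_K)$. So we can choose
$u\in\ker\rho_B$ with
$$\langle x\nu(\varphi_b),\bar h(u)\rangle
=-\phi(x)\langle w,\bar h\rangle_{q_i}$$
for all $x\in V_b$ and $\bar h\in H^1(G_\Sigma,\Ad(1))$.

By (\ref{onto}) there is a product $\gamma$ of conjugates of $u$ such that
$h(\gamma)=\theta h(u)$ for all $l$ and all $h\in H^1(G_\Sigma,M_l^*)$. It
fixes $\Delta_b$, since $\rho_B(\gamma)=1$. It fixes $\Delta_l$ for $l\neq i$,
since $\theta=0$ in $B_l$. For $l=i$, let $\bar h$ be the image of $h$ under
the dual of $\Ad\simeq\theta M_i\subset M_i$. Then
$$\langle Z,h(\gamma)\rangle=\langle x\nu(\varphi_b),\bar h(u)\rangle
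=-\langle\theta\phi(x)w,h\rangle_{q_i}.$$
So (\ref{ortho}) holds for the class $\phi(x)w$, and (\ref{shift}) gives the
required change in $\Delta_i$.

As $\lambda\neq0$, translation by a suitable $\gamma$ multiplies the function
in (\ref{goal}) by a root of unity different from $1$. Lemma \ref{cheb} now
gives (\ref{goal}). \done

\subsection{A result on multiplicities}

Put $D_0=\lfloor t/8\rfloor$. We shall use only the finitely many
coefficients of degree at most $D_0$. We may therefore pass to a limit of
their joint laws, in which Proposition \ref{equi} holds exactly. We condition
on $\cal E$; if its limiting probability is zero it can be discarded.

Choose disjoint sets $C_1,C_2$ of $m=\lfloor t/3\rfloor$ special upper
positions. Let $(*)$ be the following event.
\begin{quote}
Every non-zero point of ${\cal X}(\overline{\F}_p)$ at which the linear parts
of all the $f_i$ vanish has at least $D_0$ non-zero coordinates in each of
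$C_1$ and $C_2$.
\end{quote}

\begin{lemma}\label{support}
The probability $\delta_0$ that $(*)$ fails is $O(2^{-t/6})$.
\end{lemma}

\pf At such a point the $A_j$ are linear functions of $x=(x_j)$, so $x\neq0$.
The linear parts of the $y_j$ are defined over $\F_p$. Hence, if $(*)$ fails,
those with $j$ non-scalar vanish at some non-zero $x\in\F_p^n$ having fewer
than $D_0$ non-zero coordinates in $C_1$ or in $C_2$. There are at most
$2^{m+1}p^{n-m+D_0}$ such vectors.

For an upper position $j$, the coefficients in $y_j$ of all the $x_i$ with
$i\neq j$ are uniform, and they are independent as $j$ varies. So a given
$x\neq0$ is a solution with probability at most $p^{1-(0.99t-s)}$. As
$n\leq t+2s$ and $s\leq t/250$, we get
$$\delta_0\ll2^{t/3}p^{(0.022-1/3+1/8)t}\leq2^{-t/6},$$
using $p\geq7$. \done

For an $\m$-primary ideal $I$, write $e(I;\cdot)$ for Samuel multiplicity,
extended linearly to cycles. Put
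$$I_D=(f_1,\ldots,f_n)+\m^D,\qquad\mu_D=e(I_D;{\cal O})\qquad(D\geq1).$$
Let $I_0={\cal O}$, with all multiplicities zero, so that $\mu_0=0$. The
sequence $\mu_D$ is non-decreasing, $\mu_1=4^s$, and $\mu_D$ depends only on
the terms of degree less than $D$.

Divide the $f_i$ into two groups. The second group consists of the $y_j$ with
$j\in C_2$, and the first of all the others. Fix $1\leq D\leq D_0$. Let
${\cal M}_1$ be the $\F_p$-span of the squarefree monomials of degree $D$ in
the variables of $C_2$, and define ${\cal M}_2$ likewise using $C_1$. For an
equation in group $g$, we call its component in ${\cal M}_g$ its {\it free
part}. Let ${\cal F}_D$ denote all the other coefficients of degree at most
$D$. By Proposition \ref{equi}, given ${\cal F}_D$ the free parts are
independent and uniform.

\begin{prop}\label{mult}
For $1\leq D\leq D_0$ we have
$$\E\big(1_{(*)}\,(\mu_{D+1}-\mu_{D-1})\mid{\cal F}_D\big)
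\leq\kappa\,(\mu_D-\mu_{D-1}).$$
\end{prop}

\pf We extend scalars to $\overline{\F}_p$, and drop the terms of degree
greater than $D$ from the $f_i$. Put $I=I_D$ and $J=I_{D-1}$. Both are
determined by ${\cal F}_D$.

We use Rees's degree formula [Re]. Let $A$ be a complete local domain of
dimension $d\geq1$, and $I$ an ideal primary to the maximal ideal. The
finitely many Rees valuations $v$ of $I$ carry positive weights $d_v$ such
that
$$e(I;A)=\sum_vd_v\,v(I),\qquad e(I;A/zA)=\sum_vd_v\,v(z)$$
for every non-zero $z$ in the maximal ideal. In particular
$e(I;A/zA)\geq e(I;A)$ for $z\in I$. If $J\supset I$ is proper and $z\in J$
is general, then $\sum d_vv(J)=e(I;A/zA)\geq e(J;A/zA)\geq e(J;A)$. Hence
\begin{equation}\label{mixed}
\sum_vd_v\,(v(I)-v(J))\leq e(I;A)-e(J;A).
\end{equation}
This also holds for $J=A$.

By the {\it initial form} of $z\in I$ at $v$ we mean its class modulo the
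elements of value greater than $v(I)$. The divisor $v$ of the normalised
blow-up has dimension $d-1$, and the generators of any reduction of $I$
define a finite map on it. So their initial forms span a space of dimension
at least $d$ over $\overline{\F}_p$.

If $(*)$ holds, then for each $g$ the $f_i$ and ${\cal M}_g$ generate a
reduction of $I$. We check this on a valuation $v$ centred at $\m$. If the
linear parts of the $f_i$ do not all vanish at the centre of $v$ on
${\bf P}({\cal X})$, then some $f_i$ has value $v(\m)$. If they do, then by
$(*)$ some monomial of ${\cal M}_g$ has value $Dv(\m)$.

We now cut ${\rm Spec}\,{\cal O}$ by $n$ hypersurfaces, revealing one at a
time. Replace the equations of each group by the combinations given by a
uniformly random invertible matrix over $\F_p$. The new free parts are still
independent and uniform. We take the first group, and then the second. We
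abandon the process, with contribution zero, as soon as $(*)$ has become
impossible.

Start with the cycle ${\cal V}_0=[{\rm Spec}\,{\cal O}]$. Suppose that
${\cal V}_i$, of dimension $d=n-i$, has been constructed, and let $f$ be the
next equation. Choose $z\in f+\m^{D+1}$ so general that
\begin{equation}\label{cap}
v(z)\leq(D+1)v(\m)
\end{equation}
for every Rees valuation $v$ of $I$ on every component of ${\cal V}_i$. Then
$z$ meets ${\cal V}_i$ properly, and we let ${\cal V}_{i+1}$ be the
intersection cycle. Note that $z\in I_{D+1}$, and that $z$ and $f$ have the
same initial forms.

Fix one of these $v$. Suppose that $d'$ equations of the current group $g$
remain, including $f$. The equations already used have initial form zero,
because on ${\cal V}_i$ they lie in $\m^{D+1}$. There are two cases.

{\it Case 1: $v(I)<Dv(\m)$.} The elements of $\m^D$ have initial form zero.
The $d$ remaining equations must then have linearly independent initial
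forms. So $v(z)=v(I)$, whatever the random choices are.

{\it Case 2: $v(I)=Dv(\m)$.} Then $v(J)=(D-1)v(\m)$, and (\ref{cap}) gives
$$v(z)-v(I)\leq v(\m)=v(I)-v(J).$$
Since $(*)$ is still possible, the initial forms of ${\cal M}_g$, of the
equations of group $g$, and of $d-d'$ further elements span a space of
dimension at least $d$. Consider the $\F_p$-linear map that sends a vector of
coefficients and an element of ${\cal M}_g$ to the initial form of the
corresponding combination of the equations of group $g$, with that element
as free part. It has rank at least $d'$. The free part of $f$ is uniform, and
its vector of coefficients is uniform outside a subspace of codimension $d'$.
Hence $v(z)>v(I)$ with probability at most
$$\frac{p^{-d'}}{1-p^{-d'}}=\frac1{p^{d'}-1}.$$

Summing over $v$ and over the components, and using (\ref{mixed}), we obtain
$$\E\big(e(I;{\cal V}_{i+1})-e(I;{\cal V}_i)\big)\leq
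\frac{e(I;{\cal V}_i)-e(J;{\cal V}_i)}{p^{d'}-1},$$
the expectation being conditional on the earlier steps. All the hypersurfaces
lie in $J$, so $e(J;{\cal V}_i)\geq\mu_{D-1}$. Therefore the non-negative
quantity $e(I;{\cal V}_i)-\mu_{D-1}$ is multiplied at this step, in
expectation, by at most $(1-p^{-d'})^{-1}$. The product of these factors over
the two groups is at most $\kappa$.

The initial value of the quantity is $\mu_D-\mu_{D-1}$. At the end,
$e(I;{\cal V}_n)$ is the multiplicity of a parameter ideal contained in
$I_{D+1}$, so it is at least $\mu_{D+1}$. This proves the proposition. \done

\subsection{End of proof}

Put $u_D=\E\big(1_{(*)}(\mu_{D+1}-\mu_D)\big)$. Proposition \ref{mult} with
$D=1$ gives $u_1\leq(\kappa-1+\delta_0)4^s$. For $D\geq2$ the event $(*)$ is
determined by ${\cal F}_D$, and the proposition gives
$u_D\leq(\kappa-1)u_{D-1}$. Since $\kappa-1<1/2$, we deduce that
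\begin{equation}\label{final}
u_{D_0}\ll4^s2^{-D_0},\qquad
\E\big(1_{(*)}\mu_{D_0}\big)\leq\Big(\frac1{2-\kappa}+2\delta_0\Big)4^s.
\end{equation}

Call the pair $(Q,\epsilon)$ {\it good} if $(*)$ holds and
$\mu_{D_0+1}=\mu_{D_0}$. In a formally equidimensional local ring, if one
$\m$-primary ideal is contained in another with the same multiplicity, then
it is a reduction of it [Re1]. So for a good pair $I_{D_0+1}$ is a reduction
of $I_{D_0}$. Since $I_{D_0+1}\subset(f_1,\ldots,f_n)+\m I_{D_0}$, the ideal
$(f_1,\ldots,f_n)$ is a reduction too. It is thus a parameter ideal of
multiplicity $\mu_{D_0}$. As $\cal O$ is Cohen--Macaulay, (\ref{upper}) gives
$$n(Q,\epsilon)\leq\mu_{D_0}.$$

The $\mu_D$ are integers, so a given $\epsilon$ fails to be good with
probability at most $\delta_0+u_{D_0}$. There are $2^a$ choices of
$\epsilon$. The probability that one of them is not good is therefore
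$$\ll2^{t/10}\big(2^{-t/6}+4^{t/250}2^{-t/8}\big),$$
which is exponentially small.

Let $\cal G$ consist of the $Q$ that were not discarded and for which every
$\epsilon$ is good. Its complement is exponentially small once $X$ is large.
Sum the second inequality of (\ref{final}) over $\epsilon$ and divide by
$e(Q)=2^a4^s$. Then average over the choices of $Q_0$ and over the boxes.
Since $\mu_{D_0}\leq D_0^n4^s$ is bounded in terms of $t$, the return from
the limiting law to finite $X$ costs only $o(1)$. This gives the stated bound
for the mean of $n(Q)/e(Q)$ on $\cal G$, and proves Theorem \ref{main}.

\vspace{3mm}

\noindent{\bf Remarks.}
\begin{itemize}
\item The upper bound (\ref{upper}) and its estimation concern only the
deformation ring. The modularity of lifts enters through the lower bound of
Proposition \ref{lower}.
\item We use coefficients of degree proportional to $t$, and we need their
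equidistribution with an error that is small in terms of $t$. This is why $t$
is fixed before $X\rightarrow\infty$. We have not proved the corresponding
statement for the natural density of all $Q\leq X$.
\item We do not know whether $n(Q)/e(Q)$ tends to $1$ in probability.
\item For $t=1$ there are no multilinear coefficients at all. This is why the
method says nothing about the analogue of Mazur's question for a single level
raising prime.
\end{itemize}

\section{References}

\begin{description}
\item[{[DDT]}] Darmon, H., Diamond, F., Taylor, R., {\it Fermat's last
theorem}, Current Developments in Mathematics 1995, 1--154.

\item[{[DT]}] Diamond, F., Taylor, R., {\it Non-optimal levels of mod $l$
modular representations}, Invent. Math. 115 (1994), 435--462.

\item[{[Ge]}] Gerth, F., {\it The $4$-class ranks of quadratic fields},
Invent. Math. 77 (1984), 489--515.

\item[{[Go]}] Gowers, W. T., {\it Hypergraph regularity and the
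multidimensional Szemer\'edi theorem}, Ann. of Math. 166 (2007), 897--946.

\item[{[K]}] Khare, C., {\it On isomorphisms between deformation rings and
Hecke rings}, Invent. Math. 154 (2003), 199--222.

\item[{[KLR]}] Khare, C., Larsen, M., Ramakrishna, R., {\it Constructing
semisimple $p$-adic Galois representations with prescribed properties},
Amer. J. Math. 127 (2005), 709--734.

\item[{[KR]}] Khare, C., Ramakrishna, R., {\it Finiteness of Selmer groups
and deformation rings}, Invent. Math. 154 (2003), 179--198.

\item[{[KR1]}] Khare, C., Ramakrishna, R., {\it Lifting torsion Galois
representations}, Forum Math. Sigma 3 (2015), e14.

\item[{[KW]}] Khare, C., Wintenberger, J.-P., {\it Serre's modularity
conjecture (II)}, Invent. Math. 178 (2009), 505--586.

\item[{[Ki]}] Kisin, M., {\it The Fontaine--Mazur conjecture for $GL_2$},
J. Amer. Math. Soc. 22 (2009), 641--690.

\item[{[Man]}] Manning, J., {\it Patching and multiplicity $2^k$ for Shimura
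curves}, Algebra Number Theory 15 (2021), 387--434.

\item[{[Ma]}] Mazur, B., {\it Modular curves and the Eisenstein ideal},
Publ. Math. IHES 47 (1977), 33--186.

\item[{[Mo]}] Morishita, M., {\it Milnor invariants and Massey products for
prime numbers}, Compos. Math. 140 (2004), 69--83.

\item[{[R]}] Ramakrishna, R., {\it Deforming Galois representations and the
conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002),
115--154.

\item[{[Re]}] Rees, D., {\it Degree functions in local rings}, Proc.
Cambridge Philos. Soc. 57 (1961), 1--7.

\item[{[Re1]}] Rees, D., {\it $\mathfrak a$-transforms of local rings and a
theorem on multiplicities of ideals}, Proc. Cambridge Philos. Soc. 57 (1961),
8--17.

\item[{[Ri]}] Ribet, K., {\it On modular representations of
${\rm Gal}(\overline{\Q}/\Q)$ arising from modular forms}, Invent. Math. 100
(1990), 431--476.

\item[{[Sh]}] Shotton, J., {\it Local deformation rings for $GL_2$ and a
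Breuil--M\'ezard conjecture when $\ell\neq p$}, Algebra Number Theory 10
(2016), 1437--1475.

\item[{[Sm]}] Smith, A., {\it $2^\infty$-Selmer groups, $2^\infty$-class
groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\item[{[St]}] Stark, H. M., {\it Some effective cases of the Brauer--Siegel
theorem}, Invent. Math. 23 (1974), 135--152.

\item[{[SV]}] St\"uckrad, J., Vogel, W., {\it An algebraic approach to the
intersection theory}, Queen's Papers in Pure and Appl. Math. 61 (1982).

\item[{[TW]}] Taylor, R., Wiles, A., {\it Ring-theoretic properties of
certain Hecke algebras}, Ann. of Math. 141 (1995), 553--572.

\item[{[TZ]}] Thorner, J., Zaman, A., {\it A unified and improved Chebotarev
density theorem}, Algebra Number Theory 13 (2019), 1039--1068.

\item[{[WW]}] Wake, P., Wang-Erickson, C., {\it The rank of Mazur's
Eisenstein ideal}, Duke Math. J. 169 (2020), 31--115.

\item[{[W]}] Wiles, A., {\it Modular elliptic curves and Fermat's last
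theorem}, Ann. of Math. 141 (1995), 443--551.
\end{description}

\end{document}
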